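\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\lO}{\mathcal{O}}
\newcommand{\ad}{\operatorname{Ad}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\abc}{\renewcommand{\labelenumi}{(\alph{enumi})}}
\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{defi}{Definition}

\title{Passive Vacua and Quantum Fields in Gravitational Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a quantum field theory on Minkowski space-time of dimension at least three determines its own coupling to plane-fronted gravitational waves. Apart from the usual axioms we assume only that uniformly accelerated observers find the vacuum in equilibrium; no Lagrangian, stress tensor or conformal symmetry is needed. For pp-waves whose profile grows at most quadratically we construct, without perturbation theory, a unitary dynamics that respects the light cones of the curved metric. It gives a local, covariant net with a distinguished vacuum, and this net is the original one on every flat slab. Under a regularity condition no other causal coupling exists. Observables localized inside the wave are obtained from a bound on a two-point function.
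\end{abstract}

\section{Introduction}
In algebraic quantum field theory (\cite{ha92}) a theory is a net of observable algebras, and on Minkowski space-time its vacuum is singled out by the spectrum condition. On a curved space-time both the net and a substitute for the vacuum have to be found.
For de-Sitter and Anti-de-Sitter space-time it was shown in \cite{bb99}, \cite{bfs00} and \cite{bs04} that thermodynamic stability for accelerated observers is a good substitute for the spectrum condition. Strich \cite{st08} unified these results, included Minkowski space-time, and asked for further space-times with such distinguished states. All these arguments need a large symmetry group, and they assume that the net on the curved space-time is already given. The transplantation method of \cite{bms01} does produce nets, but between conformally flat space-times. In the locally covariant framework of \cite{bfv03} the response of a theory to curvature is part of the data.

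In this note we show that for an infinite-dimensional family of curved space-times, the net and its vacuum can both be derived from the stability of the Minkowski vacuum. These are the pp-waves
\begin{equation}\label{metric}
g_V=2\,du\,dv+2V(u,y)\,du^2-|dy|^2,\qquad (u,v,y)\in\R\times\R\times\R^n,\quad n\geq1,
\end{equation}
where $V$ and $|\nabla_yV|^2$ grow at most quadratically in $y$. In general they have a single Killing field and are not conformally flat. They include the exact plane gravitational waves, which by \cite{ca26} are all the distinguishing Ricci-flat pp-waves in four dimensions. For every Minkowski theory that shows the Unruh effect we construct operators $P(f)$ from the wedge algebras, and we prove that the light-front Hamiltonian $H+P(V(u,\cdot))$ generates a dynamics which is causal for $g_V$. We also prove that it is the only regular one with this property. This is a model independent equivalence principle for gravitational waves.

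Several ingredients have a history. Free fields on plane waves, and the absence of particle creation, go back to Gibbons \cite{gi75}. Interacting fields have been treated in perturbation theory (e.g.\ \cite{hs11}), and conformal theories on conformally flat plane waves by a Weyl transformation (e.g.\ \cite{kmp26}). The Galilean form of light-front dynamics is due to Susskind \cite{su68}. In the physics literature a shock wave is known to act through the averaged null energy operator (\cite{ahkt17}, \cite{kksz19}), and causality is known to restrict non-minimal couplings (\cite{cemz16}). Closest to our starting point is the work of Casini, Test\'e and Torroba \cite{ctt17}. They argued, in part from half-sided modular inclusions, that the modular Hamiltonian of a cut of a null plane depends linearly on the cut. Theorem \ref{cuts} below is a rigorous form of their statement. For free fields it was proved in \cite{mtw22}, and a version for theories with a stress tensor enters the work on scale invariance reviewed in \cite{na26}. We know of no earlier construction of the dynamics of a general theory on the space-times (\ref{metric}).

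Section 2 shows that commuting half-sided translations generate a vector lattice. In section 3 this is used to construct the operators $P(f)$. Section 4 contains the main results: the dynamics (Theorem \ref{dyn}), its causality (Theorem \ref{caus}), the net and its vacuum (Theorem \ref{net}) and uniqueness (Theorem \ref{uniq}). These theorems do not assert that a small region in the curved part of the space-time contains nontrivial observables. For that we need a short-distance assumption (Theorem \ref{inside}).

\section{Half-sided translations and vector lattices}
Let $\M$ be a von Neumann algebra on a separable Hilbert space $\Hi$, with a cyclic and separating unit vector $\Omega$ and modular objects $\Delta$, $J$. We put
$$
K=-\tfrac{1}{2\pi}\log\Delta,\qquad \delta_\lambda=\ad\lambda^{iK}\quad(\lambda>0),
$$
and write $K_\B$ for the corresponding generator of another algebra $\B$. The quadratic form of an operator $Q$ is denoted by $\langle Q\rangle_\psi$. We say that a vector $\xi$ \emph{belongs to} a von Neumann algebra $\B$ if $(\xi,B\Omega)=(\Omega,B\xi)$ for all $B\in\B'$. These vectors form a closed real subspace. It equals $\overline{\B_{sa}\Omega}$ if $\Omega$ is cyclic and separating for $\B$, and $\R\Omega$ if $\B=\C1$.

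We use four facts from modular theory.
\begin{quote}
{\bf(M1)} (\cite{bo92}) If $Y\geq0$ is selfadjoint, $Y\Omega=0$ and $\ad e^{isY}\M\subset\M$ for $s\geq0$, then $\delta_\lambda(Y)=\lambda Y$ and $JYJ=Y$.

{\bf(M2)} (\cite{wi93}, \cite{az05}) If $\Omega$ is cyclic for $\B\subset\M$ and $\delta_\lambda(\B)\subset\B$ for $\lambda\geq1$, then $\B=\ad e^{iY}\M$ with $Y$ as in (M1).

{\bf(M3)} (\cite{bo95}, \cite{az05}) If $Y$ is unitary, $Y\Omega=\Omega$ and $Y\M Y^*\subset\M$, then $\lambda\mapsto\delta_\lambda(Y)$ extends to a strongly continuous function on $\{\im\lambda\geq0\}\setminus\{0\}$, bounded by $1$ and analytic in the interior. Its value at $-\lambda<0$ is $J\delta_\lambda(Y)J$.

{\bf(M4)} If $\Omega$ is cyclic for $\B\subset\M$, then $\langle K_\B\rangle_\psi\leq\langle K\rangle_\psi$ for $\psi\in D(K_\B)\cap D(K)$. If $\xi\in D(K)$ belongs to $\M$, then $\langle K\rangle_\xi\geq0$.
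\end{quote}
The first part of (M4) follows from $\Delta_\B\geq\Delta$ and the operator monotonicity of the logarithm. The second is a form of passivity, and follows from $\|\Delta^{1/2}\xi\|=\|\xi\|$ and $-\log x\geq1-x$.

Let $Q$ be selfadjoint with
\begin{equation}\label{weight}
Q\Omega=0,\qquad\delta_\lambda(Q)=\lambda Q,
\end{equation}
and put $\M(Q)=\ad e^{iQ}\M$. Then
\begin{equation}\label{cocycle}
\lambda^{iK_{\M(Q)}}=e^{i(1-\lambda)Q}\lambda^{iK},\qquad\delta_\lambda(\M(Q))=\M(\lambda Q).
\end{equation}
In particular $\M(Q)$ determines $Q$. We write $Q\succeq0$ if $\M(Q)\subset\M$. By (M2) this implies $Q\geq0$.

\begin{defi}
A real vector space $E$ of strongly commuting selfadjoint operators is {\rm admissible} if each of its elements fulfills (\ref{weight}) and is a difference of two elements $\succeq0$ of $E$.
\end{defi}
Sums are understood as closures. In an admissible space $\M(Q+Q')=\ad e^{iQ}\M(Q')$. Hence the elements $\succeq0$ form a pointed convex cone, and $Q\succeq Q'$ means $\M(Q)\subset\M(Q')$. From (M1) we get
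\begin{equation}\label{mirror}
JQJ=Q,\qquad J\M(Q)J=\M(-Q)'.
\end{equation}
Order properties of half-sided modular inclusions have been studied in \cite{bo97} and \cite{ko25}. What we need is the following.

\begin{lemma}\label{lattice}
Every admissible space is contained in an admissible space $E$ which is a vector lattice for $\succeq$, and in which every finite nonempty $F\subset E$ satisfies
\begin{equation}\label{supinf}
\M(\sup F)=\bigcap_{Q\in\conv F}\M(Q),\qquad\M(\inf F)=\bigvee_{Q\in\conv F}\M(Q).
\end{equation}
\end{lemma}
\begin{proof}
By Zorn's lemma there is a maximal admissible $E$ containing the given space. After a translation we may assume $0\in F$. Let $\B\subset\M$ be the intersection in (\ref{supinf}). The set $F$ has an upper bound $Y\in E$, and every upper bound satisfies $\M(Y)\subset\B$. So $\Omega$ is cyclic for $\B$. For $\lambda\geq1$ we have $\lambda\conv F\supset\conv F$ and therefore $\delta_\lambda(\B)\subset\B$. By (M2), $\B=\M(X)$ with $X\succeq0$.

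Now let $Y\succeq0$ be in $E$. For $s\geq0$ the map $\ad e^{isY}$ sends each $\M(Q)$, $Q\in E$, into itself, and hence also $\B$. By (M1) the modular groups of $\B$ and of $\M$ scale $Y$ in the same way. By (\ref{cocycle}), $Y$ then commutes with $e^{i(1-\lambda)X}$ for all $\lambda>0$. Thus $E+\R X$ is admissible, and $X\in E$ by maximality. It is an upper bound of $F$, and we have seen that every other upper bound dominates it. The statement on infima follows by conjugating with $J$.
\end{proof}

\section{Cuts of a null plane}
\subsection{Basic setup}
Minkowski space-time is (\ref{metric}) with $V=0$. We are given an isotonous and local net $\lO\mapsto\A(\lO)$ of von Neumann algebras on a separable Hilbert space $\Hi$, indexed by open sets. Each $\A(\lO)$ is generated by the algebras of the double cones with closure in $\lO$. The net is covariant under a strongly continuous unitary representation $U$ of the proper orthochronous Poincar\'e group with positive energy, and the translation invariant vectors are the multiples of an invariant unit vector $\Omega$. The translations are written $e^{i(uH+vN-y\cdot\Pi)}$. Then $H,N\geq0$, $|\Pi|^2\leq2HN$ and $\ker N=\C\Omega$.

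Let $W=\{u<0,\ v>0\}$, $\M=\A(W)$ and $\Lambda_\lambda(u,v,y)=(u/\lambda,\lambda v,y)$. We assume:
\begin{quote}
{\bf(RS)} (Reeh-Schlieder property): $\Omega$ is cyclic for $\A(\lO)$ if $\lO\neq\emptyset$.

{\bf(U)} (Unruh effect): $\lambda^{iK}=U(\Lambda_\lambda)$ for $\lambda>0$.
\end{quote}
Both hold for local nets generated by Wightman fields (\cite{bw75}). For weakly additive nets, (U) follows if $\Omega$ is passive, weakly mixing and noncentral for uniformly accelerated observers (\cite[Theorem 5]{st08}). By Takesaki's theorem (U) implies wedge duality, $\A(W')=\M'$.

For a compact set $Z$ we put $\A[Z]=\bigcap_{\lO\supset Z}\A(\lO)$. For a convex open set $\lO$ we let $\A^d(\lO)$ be the intersection of the algebras of all wedges (Poincar\'e images of $W$) containing $\lO$. This is the usual dual net.

An affine function $a$ on $\R^n$ defines the Poincar\'e transformation
$$
\gamma_a(u,v,y)=\big(u,\ v+a(y)+\tfrac u2|\nabla a|^2,\ y+u\nabla a\big).
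$$
One has $\gamma_a\gamma_{a'}=\gamma_{a+a'}$ and $\Lambda_\lambda\gamma_a\Lambda_\lambda^{-1}=\gamma_{\lambda a}$. The wedges
$$
W_a=\gamma_aW=\{u<0,\ v>a(y)-\tfrac u2|\nabla a|^2\}
$$
are those whose future horizon lies in the null plane $u=0$. Reversing both inequalities gives $W_a'$. The future light cone of a point $x=(u,v,y)$ with $u<0$ meets the null plane in the graph of $q_x(z)=v+|z-y|^2/(2|u|)$, and
\begin{equation}\label{parab}
x\in\overline{W_a}\iff a\leq q_x.
\end{equation}

Finally let $w(y)=1+|y|^2$, and let $\F$ be the space of real Borel functions on $\R^n$ with $|f|\leq cw$ for some $c$. A \emph{dominated limit} in $\F$ is the pointwise limit of a sequence with a common $c$. We fix a smooth, concave, nondecreasing function $\vartheta$ on $\R$ which is the identity on $(-\infty,1]$ and constant on $[2,\infty)$. The functions $w_k=k\vartheta(w/k)$ increase to $w$ and satisfy $|\nabla w_k|^2\leq4w_k$.

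\subsection{The algebra of a cut}
\begin{thm}\label{cuts}
There is a unique linear map $f\mapsto P(f)$ from $\F$ onto an admissible space such that, with $\M(f)\doteq\M(P(f))$:
\abc
\begin{enumerate}
\item $e^{iP(a)}=U(\gamma_a)$ for affine $a$; in particular $P(1)=N$.
\item In a joint spectral representation, $P(f)$ is multiplication by $\omega\mapsto\int f\,d\mu_\omega$, where the $\mu_\omega$ are positive measures on $\R^n$ with $\int w\,d\mu_\omega<\infty$.
\item If $f\geq g$, then $\M(f)\subset\M(g)$.
\item If $h\in\F$ is convex, then $\M(h)=\bigcap_{a\leq h}\A(W_a)$.
\item If $f$ is bounded and upper semicontinuous, then $\M(f)$ is generated by the $\M(h)$ with $h\geq f$ convex and piecewise affine.
\end{enumerate}
\end{thm}
By (b), $e^{iP(f)}$ is strongly continuous under dominated limits. Inclusions between the algebras $\M(f)$ therefore pass to such limits, and we use this without further comment. Formally $P(f)$ is $\int f(y)T_{vv}(0,v,y)\,dv\,dy$, but no stress tensor is assumed to exist.

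\begin{proof}
Define $P(a)$ for affine $a$ by (a). These operators commute and fulfill (\ref{weight}). To obtain an admissible space we need one more operator, which dominates them.

Let $\B_\sigma=\bigcap\{\A(W_a)\,|\,a\leq\sigma|y|^2/2\}$ for $\sigma>0$, and let $x_\sigma=(-1/\sigma,0,0)$. By (\ref{parab}) the intersection runs over the $W_a$ whose closure contains $x_\sigma$. They all contain the part of the open future cone of $x_\sigma$ with $u<0$, so $\Omega$ is cyclic for $\B_\sigma$. Also $\delta_\lambda(\B_1)=\B_\lambda\subset\B_1\subset\M$ for $\lambda\geq1$. By (M2) there is $C\succeq0$ with $\B_\sigma=\M(\sigma C)$. It commutes with $N$ by the argument in the proof of Lemma \ref{lattice}.

Let $a$ be linear, and let $\gamma_a^\sigma$ be $\gamma_a$ conjugated with the translation by $x_\sigma$. This transformation preserves $u$ and fixes $x_\sigma$, so it permutes the wedges defining $\B_\sigma$. Hence $U(\gamma_a^\sigma)$ commutes with the modular unitaries $e^{i(1-\lambda)\sigma C}\lambda^{iK}$ of $\B_\sigma$. Put $\lambda=1-t/\sigma$ and let $\sigma\to\infty$. It follows that $U(\gamma_a)$ commutes with $e^{itC}$ for all $t$. By the definition of $\B_\sigma$,
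\begin{equation}\label{dom}
P(a)\preceq\sigma C\quad\text{whenever }a\leq\sigma|y|^2/2.
\end{equation}
Every affine function is below $|y|^2/2$ up to a constant. So the span of $C$ and the $P(a)$ is admissible, and we enlarge it to a vector lattice $E$ by Lemma \ref{lattice}.

Let $\cL$ be the vector lattice of piecewise affine functions, that is, of functions $f=\Phi(1,y_1,\dots,y_n)$ where $\Phi$ is built from linear combinations, maxima and minima. Put $P(f)=\Phi(N,P(y_1),\dots,P(y_n))$, evaluated in $E$. This is well defined. Indeed, if $\Phi(1,y)=0$ for all $y$, then $\Phi(\max(t,0),y)=0$ for all real $t$ and all $y$, by homogeneity and continuity. An identity of this kind which holds in $\R$ holds in every vector lattice (\cite{ba68}), and $N\succeq0$. So $P:\cL\to E$ is a linear lattice homomorphism. By (\ref{dom}), $P(h)\preceq\sigma C$ for convex $h\in\cL$ with $h\leq\sigma|y|^2/2$. In particular
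\begin{equation}\label{tight}
0\leq P\big((|y|_\infty-k)_+\big)\leq C/(2k).
\end{equation}

Represent the elements of $E$ as functions on a measure space. Let $\cL_0$ be the countable set of elements of $\cL$ with rational coefficients. For almost every point $\omega$ the functional $f\mapsto P(f)(\omega)$ is positive and $\mathbb Q$-linear on $\cL_0$. The compactly supported elements of $\cL_0$ are dense in $C_0(\R^n)$, so on them it is given by a finite measure $\mu_\omega$. If $0\leq f\in\cL_0$ and the integer $m$ is large, the functions $f_k=(f-m(|y|_\infty-k)_+)_+$ have compact support and increase to $f$. Moreover $P(f-f_k)\to0$ almost everywhere by (\ref{tight}). Hence $P(f)(\omega)=\int f\,d\mu_\omega$ for $f\in\cL_0$, and by approximating the coefficients the same holds almost everywhere for each $f\in\cL$. Letting convex elements of $\cL_0$ increase to $|y|^2/2$ gives $\int|y|^2d\mu_\omega\leq2C(\omega)<\infty$.

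We now define $P$ on $\F$ by (b). The set of $f\in\F$ for which $P(f)$ and $P(|f|)$ fulfill (\ref{weight}) and $\M(|f|)\subset\M$ contains $\cL$ and is closed under dominated limits. So it is all of $\F$. This gives admissibility and (c).

For convex $h\in\cL$, (d) follows from (c) and (\ref{supinf}). A general convex $h\in\F$ is an increasing limit of such functions, which gives (d) in general. For (e), write $f=\inf_ih_i$, where the $h_i$ enumerate the functions $b+m|y-z|_\infty\geq f$ with rational $b$, $z$ and $m\geq0$. By (\ref{supinf}), $\M(\min_{i\leq k}h_i)$ is generated by algebras of the required kind, and we let $k\to\infty$.

Finally, (d) and (\ref{cocycle}) determine $P(h)$ for convex $h$. Each element of $\cL$ is a difference of two convex ones, so (b) gives uniqueness.
\end{proof}
By uniqueness, $P$ is covariant under translations and rotations of $y$. The next lemma says that $\M(f)$ contains the observables whose future crosses the null plane above the cut $v=f(y)$.

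\begin{lemma}\label{loc}
Let $f\in\F$.
\abc
\begin{enumerate}
\item If $\lO\subset\{u<0\}$ is open and convex and its future meets $u=0$ only in points with $v\geq f(y)$, then $\A^d(\lO)\subset\M(f)$.
\item If $f$ is upper semicontinuous, $Z\subset\{u\leq0\}$ is compact and its causal future meets $u=0$ only in points with $v>f(y)$, then $\A[Z]\subset\M(f)$.
\end{enumerate}
The same holds with $\M(f)'$ in place of $\M(f)$ if one reverses the inequalities, replaces future by past, and upper by lower.
\end{lemma}
\begin{proof}
(a) The future of $\lO$ is convex. It meets the null plane in a set $\{v>h(y)\}$ with $h$ convex and $f\leq h\leq q_x$ for all $x\in\lO$. If $a\leq h$, then $\lO\subset W_a$ by (\ref{parab}). So $\A^d(\lO)\subset\M(h)\subset\M(f)$.

(b) It suffices to treat $\min(f,k)$ for each $k$, so let $f$ be bounded above. The set $\{u=0,\ v\leq f(y)\}$ is closed and meets the causal future of any bounded set in a bounded set. Hence its causal past is closed, and $Z$ has a neighborhood $\lO$ disjoint from this past. By (a), applied to double cones, $\A(\lO\cap\{u<0\})\subset\M(f)$. Thus $\ad e^{-i\epsilon H}\A[Z]\subset\M(f)$ for small $\epsilon>0$, and we let $\epsilon\to0$.

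The reflected statements follow in the same way, since (\ref{mirror}) turns Theorem \ref{cuts}(d) into $\M(h)'=\bigcap_{a\geq h}\A(W_a')$ for concave $h$.
\end{proof}

\subsection{Propagation of cuts}
From one null plane to a later one, cuts move according to the Hopf--Lax formula.
\begin{lemma}\label{flat}
Let $\tau>0$ and $f,g\in\F$, with $f$ upper semicontinuous and
$$
g(z)\leq f(y)+\frac{|z-y|^2}{2\tau}\qquad\text{for all }y,z.
$$
Then $\M(f)\subset\ad e^{i\tau H}\M(g)$.
\end{lemma}
\begin{proof}
Truncating $f$ and $g$ to values in $[-k,k]$ preserves the hypothesis, so we may assume them bounded. By Theorem \ref{cuts}(e) we may then replace $f$ by a convex piecewise affine $h\geq f$. The function $h_\tau(z)=\inf_y\big(h(y)+|z-y|^2/(2\tau)\big)$ is convex, lies in $\F$ and dominates $g$. Let $a'\leq h_\tau$ be affine. Taking $z=y+\tau\nabla a'$ shows that $a\doteq a'+\frac\tau2|\nabla a'|^2\leq h$. Moreover $W_a\subset W_{a'}+(\tau,0,0)$. Hence $\M(h)\subset\ad e^{i\tau H}\A(W_{a'})$. Now intersect over $a'$ and use Theorem \ref{cuts}(c),(d).
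\end{proof}
Together with (M4), these inclusions give the two estimates that will control the dynamics.
\begin{lemma}\label{est}
\abc
\begin{enumerate}
\item If $f$ is $C^1$ with compactly supported gradient and $\psi\in D(H)\cap D(N)$, then
$$
2\,|\im(H\psi,P(f)\psi)|\leq\langle H\rangle_\psi+\tfrac12\langle P(|\nabla f|^2)\rangle_\psi.
$$
\item If $\xi$ belongs to $\M(w)$ and is a smooth vector for the group generated by $K$ and $N$, then $\xi\in D(P(w))$ and $\|P(w)\xi\|\leq\|\xi\|+\|K\xi\|+\|K^2\xi\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
For bounded $f$ we have $|P(f)|\leq\|f\|_\infty N$. So by (\ref{cocycle}), $K_{\M(f)}$ equals $K-P(f)$ on $D(K)\cap D(N)$.

(a) The smooth vectors of $U$ are a core for $H+N$, so let $\psi$ be one of them and put $\psi_\tau=e^{-i\tau H}\psi$. On such vectors $e^{i\tau H}Ke^{-i\tau H}=K+\tau H$. If $g$ is bounded and satisfies the hypothesis of Lemma \ref{flat}, then (M4) gives
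$$
\langle P(g)\rangle_{\psi_\tau}\leq\langle P(f)\rangle_\psi+\tau\langle H\rangle_\psi.
$$
As $\nabla f$ is bounded and uniformly continuous, we can take $g=f-\frac\tau2|\nabla f|^2-o(\tau)$ with an error independent of the point. Divide by $\tau$, let $\tau\to0$, and repeat with $-f$.

(b) Let $X=P(w_k)$. By (M4), $\langle X\rangle_\eta\leq\langle K\rangle_\eta$ for all $\eta\in D(K)\cap D(N)$ that belong to $\M(w_k)$. This algebra is mapped into itself by $\ad e^{isX}$ for $s\geq0$ and by $\delta_\lambda$ for $\lambda\geq1$. So $iX\xi$ and $iK\xi$ belong to it. Using $KX\xi=XK\xi-iX\xi$ we obtain
$$
\|X^{3/2}\xi\|^2\leq\re(X\xi,XK\xi)\leq\|X^{3/2}\xi\|\,\|X^{1/2}K\xi\|,\qquad\|X^{1/2}K\xi\|^2\leq\|K\xi\|\,\|K^2\xi\|.
$$
Now use $\|X\xi\|\leq\|\xi\|+\|X^{3/2}\xi\|$ and let $k\to\infty$.
\end{proof}

\section{Application to gravitational waves}
\subsection{The space-times}
A \emph{profile} is a real Borel function $V(u,y)=V_u(y)$, of class $C^1$ in $y$, such that on each bounded interval of $u$
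\begin{equation}\label{growth}
|V_u|+|\nabla V_u|^2\leq cw
\end{equation}
for some $c$. Profiles that agree for almost all $u$ are identified. We write $V_k\to V$ if the constants $c$ can be chosen independent of $k$ and $V_k(u,\cdot)\to V_u$ pointwise for almost all $u$. We call $V$ \emph{narrow} if it vanishes for $y$ outside a fixed ball. With a smooth cutoff function $0\leq\theta\leq1$, the narrow profiles $\theta(y/k)V$ converge to $V$.

The causal structure of (\ref{metric}) is that of a classical particle in the potential $V$ (see \cite{mi12}). For $r<s$ let
$$
S_V(r,y;s,z)=\inf\int_r^s\big(\tfrac12|\dot y(u)|^2-V(u,y(u))\big)\,du\ \in[-\infty,\infty),
$$
the infimum being over Lipschitz paths from $y$ to $z$. We write $(r,v,y)\ll(s,v',z)$ if $r<s$ and $v'-v>S_V(r,y;s,z)$. This relation is open and transitive, and for smooth $V$ it is the chronological relation of $g_V$. It defines the future and past $I^\pm$ of a set. Every open set is contained in its own future and past. Two open sets are \emph{causally disjoint} if neither meets the future of the other.

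The hyperplanes $u=s$ are called \emph{fronts}. A \emph{Brinkmann transformation} is a composition of translations of $u$, boosts $\Lambda_\lambda$, rotations of $y$ and maps
\begin{equation}\label{milne}
(u,v,y)\mapsto\big(u,\ v+\dot b(u)\cdot y+\chi(u),\ y+b(u)\big)
\end{equation}
with $\dot b$ and $\chi$ locally Lipschitz. Such a transformation $\kappa$ is an isometry from $g_V$ to $g_{V'}$ for another profile $V'$. In the case (\ref{milne}),
\begin{equation}\label{Vprime}
V(u,y)=V'(u,y+b)+\ddot b\cdot y+\dot\chi-\tfrac12|\dot b|^2.
\end{equation}
We denote by $u=s'$ the image of the front $u=s$. We let $\kappa_s$ be the Poincar\'e transformation which preserves $u=0$ and acts there on $(v,y)$ as $\kappa$ does on the front $u=s$.

A slab $r\leq u\leq s$ is \emph{flat} if $V_u$ is affine for almost all $u\in[r,s]$. In particular every single front is a flat slab. By (\ref{Vprime}), a Brinkmann transformation makes the profile vanish on any given flat slab.

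\subsection{Dynamics}
Let $\Hi_R$ be the spectral subspace $N\leq R$. It reduces $H$ and all $P(f)$. Let $\cQ_R\subset\Hi_R$ be the Hilbert space of vectors for which
$$
\|\psi\|_\cQ^2=\|\psi\|^2+\langle H\rangle_\psi+\langle P(w)\rangle_\psi
$$
is finite. It is dense in $\Hi_R$. To see this, take selfadjoint $A$ which are smooth under $U$ and localized in a double cone whose algebra lies in $\M(w)$ by Lemma \ref{loc}. The vectors $A\Omega$ are total by (RS), and their projections lie in $\cQ_R$ by Lemma \ref{est}(b).

By a \emph{solution} we mean a weakly continuous function $\psi:\R\to\cQ_R$ with
\begin{equation}\label{schr}
i\dot\psi(u)=\big(H+P(V_u)\big)\psi(u)
\end{equation}
as a distribution with values in the dual space $\cQ_R^*$.

\begin{thm}\label{dyn}
For each profile $V$ there is a unique family of unitaries $T_V(r,s)$ such that, for all $R$ and $\psi\in\cQ_R$, the function $u\mapsto T_V(r,u)^*\psi$ is a solution with value $\psi$ at $u=r$. These unitaries fix $\Omega$, commute with $N$ and satisfy $T_V(r,s)T_V(s,t)=T_V(r,t)$. Moreover:
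\abc
\begin{enumerate}
\item If $V_k\to V$, then $T_{V_k}(r,s)\to T_V(r,s)$ strongly.
\item Let $V$ be narrow and $r<s$. Put $\epsilon=(s-r)/m$, $u_j=r+j\epsilon$ and $\phi_j=\int_{u_{j-1}}^{u_j}V_u\,du$. Then $T_V(r,s)$ is the strong limit, as $m\to\infty$, of
\begin{equation}\label{trotter}
e^{i\epsilon H}e^{iP(\phi_1)}\cdots e^{i\epsilon H}e^{iP(\phi_m)}.
\end{equation}
\item For a Brinkmann transformation $\kappa$ one has $T_{V'}(r',s')U(\kappa_s)=U(\kappa_r)T_V(r,s)$.
\end{enumerate}
\end{thm}
\begin{proof}
We work in $\Hi_R$ and on a bounded interval. Functions in $L^2(du;\cQ_R)$ with derivative in $L^2(du;\cQ_R^*)$ are continuous in $\Hi_R$, and their scalar products obey the product rule (\cite[Ch.~III, Lemma 1.2]{te77}). Hence solutions have constant norm and are determined by their initial values.

Let first $V$ be narrow. Then $P(V_u)$ is bounded, and the Dyson series in the interaction picture defines unitaries $T_V(r,s)$. The product (\ref{trotter}) is given by the same series, with the generator $\ad e^{i(u-r)H}P(V_u)$ replaced by $\ad e^{i(u_j-r)H}P(V_u)$ for $u_{j-1}<u\leq u_j$. Dominated convergence gives (b). For $\psi(u)=T_V(r,u)^*\psi$ with $\psi\in\cQ_R$ we claim
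\begin{equation}\label{energy}
\|\psi(s)\|_\cQ^2\leq e^{(c+2)|s-r|}\|\psi(r)\|_\cQ^2,
\end{equation}
with $c$ from (\ref{growth}). We take $s>r$, the other case being the same.

Let $D_\epsilon=(1+\epsilon H)^{-1}$. Since $[P(V_u),HD_\epsilon]=D_\epsilon[P(V_u),H]D_\epsilon$, Lemma \ref{est}(a) gives
$$
\Big|\frac{d}{du}\langle HD_\epsilon\rangle_{\psi(u)}\Big|\leq\langle HD_\epsilon\rangle_{\psi(u)}+\tfrac12\langle P(|\nabla V_u|^2)\rangle_{D_\epsilon\psi(u)}.
$$
The last term is bounded uniformly in $\epsilon$, so by Gronwall's lemma $h(u)\doteq\langle H\rangle_{\psi(u)}$ is bounded. Put $m_k(u)=\langle P(w_k)\rangle_{\psi(u)}$. For large $k$ we have $|\nabla V_u|^2\leq cw_k$, and the limit $\epsilon\to0$ gives
$$
h(s)\leq h(r)+\int_r^s(h+c\,m_k)\,du.
$$
The derivative of $\langle P(w_k)\rangle_{D_\epsilon\psi(u)}$ is
$$
-2\im(HD_\epsilon\psi,P(w_k)D_\epsilon\psi)-2\im(D_\epsilon P(V_u)\psi,P(w_k)D_\epsilon\psi).
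$$
The first term is estimated by Lemma \ref{est}(a). The second tends to zero boundedly as $\epsilon\to0$, because $P(V_u)$ and $P(w_k)$ commute. Hence
$$
m_k(s)\leq m_k(r)+\int_r^s(h+2m_k)\,du.
$$
Adding the two inequalities, using Gronwall's lemma and letting $k\to\infty$ proves (\ref{energy}). In particular $\psi(u)$ is a solution.

Now let $V_k\to V$, and let $\psi_k$ be solutions for $V_k$ which have the same initial value and satisfy (\ref{energy}) with a common constant. They are bounded in $\cQ_R$ and uniformly Lipschitz in $\cQ_R^*$. So a subsequence converges weakly in $\cQ_R$ for every $u$. For $\eta\in\cQ_R$ and $d_k=|V_k(u,\cdot)-V_u|$,
$$
\big|(\eta,P(V_k(u,\cdot)-V_u)\psi_k(u))\big|^2\leq\langle P(d_k)\rangle_\eta\,\langle P(d_k)\rangle_{\psi_k(u)}.
$$
By Theorem \ref{cuts}(b) this tends to zero, boundedly and for almost all $u$. Thus the limit is a solution for $V$, and it satisfies (\ref{energy}) with the same constant. By uniqueness the whole sequence converges, and it converges in $\Hi$ because norms are conserved.

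Applied to $V_k=\theta(y/k)V$, this gives solutions for every profile, with a bound (\ref{energy}) whose constant depends only on $c$. The solution maps are isometric bijections of the dense subspace $\cQ_R$, and they extend to the required unitaries. Applied to an arbitrary sequence, the argument gives (a).

For translations of $u$, boosts and rotations, (c) follows from uniqueness and the covariance of $H$ and $P$. For (\ref{milne}) put
$$
G(u)=U(\kappa_u)=e^{-ib\cdot\Pi}e^{iP(\dot b\cdot y+\chi)}.
$$
The Poincar\'e relations and the covariance of $P$ give
$$
G^*HG=H+\dot b\cdot\Pi+\tfrac12|\dot b|^2N,\qquad G^*\Pi G=\Pi+\dot bN,\qquad G^*P(f)G=P(f(\cdot+b)).
$$
Since $|\Pi|^2\leq2HN$ and $P(y_i)^2\leq NP(w)$, the operators $G(u)$ and $G(u)^*$ are uniformly bounded on $\cQ_R$ and Lipschitz in $u$ as maps from $\cQ_R$ to $\Hi_R$. By (\ref{Vprime}),
$$
G^*\big(H+P(V'_u)\big)G-iG^*\dot G=H+P(V_u).
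$$
So $G$ maps solutions for $V$ to solutions for $V'$, which is (c).
\end{proof}

\subsection{Causality}
The construction made no reference to the light cones of $g_V$. They nevertheless govern the dynamics.
\begin{thm}\label{caus}
Let $r<s$ and $f,g\in\F$, with $f$ upper semicontinuous and
\begin{equation}\label{hj}
g(z)\leq f(y)+S_V(r,y;s,z)\qquad\text{for all }y,z.
\end{equation}
Then $\M(f)\subset\ad T_V(r,s)\,\M(g)$.
\end{thm}
\begin{proof}
The conclusion passes to dominated limits of $f$ and $g$, and to limits of $V$ by Theorem \ref{dyn}(a). We use this for some reductions.

Replacing $V$ by $k\vartheta(V/k)\leq V$ preserves (\ref{hj}), so we may assume $V$ bounded above. Subtracting a constant $\beta$ from $V$ and adding $\beta(s-r)$ to $g$ changes neither the hypothesis nor the conclusion. So we may assume $V\leq0$. Then $S_V\geq0$, and we may truncate $f$ and $g$ to values in $[-k,k]$. We may also lower $g$ to $-k$ outside a large ball.

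Now suppose that a path violates (\ref{hj}) for $V_l=\theta(y/l)V\leq0$. Its action is nonnegative, so it ends in that ball. It also has $\int\frac12|\dot y|^2du<2k$. It therefore stays in a ball independent of $l$, on which $V_l=V$ for large $l$. So (\ref{hj}) holds for $V_l$ when $l$ is large, and we may assume that $V$ is narrow.

With the notation of Theorem \ref{dyn}(b), put $f_0=f$ and
$$
f_j(z)=\inf_y\Big(f_{j-1}(y)+\frac{|z-y|^2}{2\epsilon}\Big)-\phi_j(z).
$$
These functions are bounded and upper semicontinuous. By Lemma \ref{flat},
\begin{equation}\label{step}
\M(f_{j-1})\subset\ad\big(e^{i\epsilon H}e^{iP(\phi_j)}\big)\M(f_j).
\end{equation}
The number $f_m(z)$ is the infimum of
$$
f(y_0)+\sum_{j=1}^m\Big(\frac{|y_j-y_{j-1}|^2}{2\epsilon}-\phi_j(y_j)\Big)
$$
over $y_0,\dots,y_{m-1}$, with $y_m=z$. Since $f$ and $V$ are bounded, we can restrict to sequences whose kinetic term is bounded independently of $m$ and $z$. The polygons through these points then have uniformly bounded length. As $\nabla V$ is bounded, the action of such a polygon differs from the above sum over $j$ by at most $c'\epsilon$. Hence $f_m\geq g-c'\epsilon$. By (\ref{step}), $\M(f)$ is contained in the conjugate of $\M(g-c'\epsilon)$ by the product (\ref{trotter}). Let $m\to\infty$.
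\end{proof}

\subsection{The net and its vacuum}
Put $\M_s(f)=\ad T_V(0,s)\,\M(f)$. For a Brinkmann transformation $\kappa$ from $V$ to $V'$ put
$$
U_\kappa=T_{V'}(0,s')\,U(\kappa_s)\,T_V(0,s)^*.
$$
By Theorem \ref{dyn}(c) this does not depend on $s$. It fixes $\Omega$ and is multiplicative in $\kappa$.

We attach algebras to three kinds of closed sets, which we call \emph{carriers}. For continuous $f\in\F$, the \emph{upper half-front} $\Sigma_s^+(f)=\{u=s,\ v\geq f(y)\}$ carries $\M_s(f)$, and the \emph{lower half-front} $\Sigma_s^-(f)=\{u=s,\ v\leq f(y)\}$ carries $\M_s(f)'$. The third kind are the compact subsets $Z$ of flat slabs. If $V$ vanishes on the slab and $u=s$ is any of its fronts, then $Z$ carries
$$
\ad\big(T_V(0,s)e^{-isH}\big)\A[Z].
$$
For a general flat slab we first make the profile vanish by some $\kappa$ and then transport back with $U_\kappa^*$. The choice of $\kappa$ does not matter. Indeed, if $V$ vanishes on a slab and $V'$ on its image, then $\kappa$ agrees there with a Poincar\'e transformation $\pi$, and
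$$
U_\kappa T_V(0,s)e^{-isH}=T_{V'}(0,s')e^{-is'H}U(\pi).
$$
For an open set $\lO$ we let $\A_V(\lO)$ be generated by the algebras of all carriers contained in $\lO$.

\begin{lemma}\label{sep}
Let $Z_1$ be a compact carrier or an upper half-front, and $Z_2$ a compact carrier or a lower half-front, with $r\doteq\max_{Z_1}u\leq s\doteq\min_{Z_2}u$. If they have open neighborhoods $\lO_1,\lO_2$ with $I^+(\lO_1)\cap\lO_2=\emptyset$, then their algebras commute.
\end{lemma}
\begin{proof}
The open set $I^+(\lO_1)$ meets the front $u=r$ in $\{v>f(y)\}$ with $f$ upper semicontinuous. Likewise $I^-(\lO_2)$ meets $u=s$ in $\{v<g(y)\}$ with $g$ lower semicontinuous. Straight paths show that $f\leq c'w$ and $g\geq-c'w$, and that $S_V(r,y;s,z)\leq c'(w(y)+w(z))$ if $r<s$. The assumption gives (\ref{hj}) if $r<s$, and $g\leq f$ if $r=s$. In both cases it follows that $f,g\in\F$. So $\M_r(f)\subset\M_s(g)$ by Theorem \ref{caus} or Theorem \ref{cuts}(c).

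The algebra of $Z_1$ lies in $\M_r(f)$. For a half-front this is Theorem \ref{cuts}(c). For a compact carrier it is Lemma \ref{loc}(b), applied in coordinates in which $V$ vanishes on its slab. In the same way the algebra of $Z_2$ lies in $\M_s(g)'$.
\end{proof}

\begin{thm}\label{net}
Let $\A$ be a net on Minkowski space-time as in section 3.1, with properties (RS) and (U). For every profile $V$ the isotonous net $\A_V$ on $(\R^{n+2},g_V)$ has the following properties.
\abc
\begin{enumerate}
\item Algebras of causally disjoint open sets commute.
\item $\ad U_\kappa\,\A_V(\lO)=\A_{V'}(\kappa\lO)$ for every Brinkmann transformation. In particular those which are isometries of $g_V$ act covariantly on $\A_V$ and leave $\Omega$ invariant.
\item If $V$ vanishes on an open slab containing the front $u=s$, then
$$
\A_V(\lO)=\ad\big(T_V(0,s)e^{-isH}\big)\A(\lO)
$$
for all bounded $\lO$ in the slab. These algebras together act irreducibly on $\Hi$, and $\Omega$ is their Minkowski vacuum.
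\item $\Omega$ is cyclic and separating for each $\M_s(f)$. The modular group of this algebra maps $\M_s(g)$ to $\M_s\big(f+e^{-2\pi t}(g-f)\big)$.
\item If $V\geq0$ does not depend on $u$, then $\Omega$ is a ground state, and hence passive, for the causal Killing field $\partial_u$.
\end{enumerate}
\end{thm}
\begin{proof}
(a) Let $Z_i\subset\lO_i$ be carriers in causally disjoint open sets. Every point with $u<s$ lies in the past of $\Sigma_s^+(f)$. So if $Z_1=\Sigma_s^+(f)$, then $\lO_2\subset\{u>s\}$, and for the same reason $Z_2$ cannot be an upper half-front. Then Lemma \ref{sep} applies. The case in which one carrier is a lower half-front is symmetric.

If both are compact, consider the smallest slabs containing them. If these are disjoint, Lemma \ref{sep} applies again. Otherwise their union is a flat slab, on which we may assume $V=0$. There $Z_1$ and $Z_2$ are spacelike separated in the Minkowski metric, since two causally related points have arbitrarily close points related by $\ll$. Their algebras then commute by the locality of $\A$.

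(b) A Brinkmann transformation maps carriers to carriers, and $\ad U_\kappa$ maps their algebras accordingly. For half-fronts this holds because $\ad U(\kappa_s)\M(f)=\M(f')$, where the graph of $f'$ is the image of the graph of $f$ under $\kappa_s$.

(c) A bounded set contains only compact carriers, and $\A(\lO)$ is generated by the $\A[Z]$ with $Z\subset\lO$. This gives the formula. The algebra of the slab is invariant under $\ad e^{ivN}$ and has $\Omega$ as a cyclic vector. As $N\geq0$, it contains the unitaries $e^{ivN}$ by the standard argument for ground states. So it contains the projection onto $\ker N=\C\Omega$, and is irreducible.

(d) This follows from (\ref{cocycle}).

(e) The flow of $\partial_u$ is implemented by the group $T_V(0,t)$. It is the strong limit of groups with the positive generators $H+P(\theta(y/k)V)$.
\end{proof}
For a wave of finite duration, (c) says that the observables before the wave determine those after it, and that the wave creates no particles from the vacuum, whatever the interaction.

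\subsection{Uniqueness}
One might expect many ways to couple a theory to the wave, for instance by adding curvature terms to a Lagrangian. We show that causality excludes them, provided they are regular in the sense below. The hypotheses refer only to the Minkowski net.

Call a unitary $T$ \emph{causal for $(V,\tau)$} if $\A^d(\lO_1)$ commutes with $\ad(Te^{-i\tau H})\A^d(\lO_2)$ whenever $\lO_1\subset\{u<0\}$ and $\lO_2\subset\{u>\tau\}$ are open, convex and causally disjoint for the profile $1_{[0,\tau]}(u)V$. The proof of Lemma \ref{sep}, with $r=0$, $s=\tau$ and Lemma \ref{loc}(a), shows that $T_V(0,\tau)$ is causal.

\begin{thm}\label{uniq}
Let $f\in C^1_c(\R^n)$ be real. Let $H_\sigma$, $\sigma\in\R$, be selfadjoint operators with $H_0=H$ and $H_\sigma\Omega=0$ such that
\abc
\begin{enumerate}
\item $e^{i\tau H_\sigma}$ is causal for $(\sigma f,\tau)$ for all $\tau>0$;
\item the family is boost covariant: $\delta_\lambda(H_\sigma)=\lambda^{-1}H_{\lambda^2\sigma}$;
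\item all $H_\sigma$ are defined on a $J$-invariant core $\cD$ of $H+N$, and for $\psi\in\cD$ the function $\sigma\mapsto\langle H_\sigma\rangle_\psi$ is continuous on $\R$ and differentiable at $0$.
\end{enumerate}
Then $H_\sigma$ is the closure of $H+\sigma P(f)$, that is, $e^{i\tau H_\sigma}=T_{\sigma f}(0,\tau)$.
\end{thm}
\begin{proof}
Let $L=\sup|\nabla f|$ and $g=-\tau f-L^2\tau^3/2$. A path of length $\ell$ which ends at $z$ after time $\tau$ has action at least $\ell^2/(2\tau)-\tau f(z)-L\tau\ell\geq g(z)$ in the potential $f$.

Let $h=\min_ia_i\leq g$ be concave and piecewise affine. By the last estimate, $W$ and $\lO_2=(\tau,0,0)+\bigcap_iW_{a_i}'$ are causally disjoint for the profile $1_{[0,\tau]}f$. The set $\bigcap_iW_{a_i}'$ is invariant under decreasing $v$. Hence every wedge containing it has the form $\{u>s,\ v<a(y)-\frac u2|\nabla a|^2\}$ with $s\leq0$ and $a\geq h$. The algebra of such a wedge contains $\A(W_a')=\M(a)'\supset\M(h)'$. So (a) gives $\M\subset\ad e^{i\tau H_1}\M(h)$. By Theorem \ref{cuts}(e) and (\ref{mirror}), the intersection of these algebras $\M(h)$ is $\M(g)$. Therefore
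$$
Y_\tau=e^{-iP(g)}e^{-i\tau H_1}
$$
satisfies the assumptions of (M3).

Fix $\psi\in\cD$ and put
$$
G_\tau(\lambda)=\frac{1}{i\tau}\big(\psi,(\delta_\lambda(Y_\tau)-1)\psi\big).
$$
By (M3) this function extends analytically to the upper half plane, with $\im G_\tau\geq0$ and with continuous boundary values on $\R\setminus\{0\}$. For $\lambda>0$, (b) gives
$$
\lim_{\tau\to0}G_\tau(\lambda)=G(\lambda)\doteq\lambda\langle P(f)\rangle_\psi-\lambda^{-1}\langle H_{\lambda^2}\rangle_\psi.
$$
At $-\lambda$ the limit is the negative of the same expression with $J\psi$ in place of $\psi$. So the boundary values converge pointwise to a real function $G$ on $\R\setminus\{0\}$, which is continuous by (c).

The functions $(G_\tau+i)^{-1}$ are bounded by $1$, so they are the Poisson integrals of their boundary values. They converge to the Poisson integral of $(G+i)^{-1}$, which is thus analytic and, by Hurwitz's theorem, has no zeros. Hence $G$ extends continuously to an analytic function on the upper half plane with $\im G\geq0$. As $G$ is real on $\R\setminus\{0\}$, the measure in its Nevanlinna representation is concentrated at $0$. This means $G(\lambda)=\beta\lambda+\beta_0-\beta_1/\lambda$ with real constants and $\beta\geq0$. So for $\sigma>0$,
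$$
\langle H_\sigma\rangle_\psi=\beta_1-\beta_0\sqrt\sigma+\sigma\big(\langle P(f)\rangle_\psi-\beta\big).
$$
By (c), $\beta_1=\langle H\rangle_\psi$ and $\beta_0=0$. The same argument for $-f$ and the family $H_{-\sigma}$ gives
$$
\langle H_\sigma\rangle_\psi=\langle H\rangle_\psi+\sigma\big(\langle P(f)\rangle_\psi+\beta'\big)\qquad(\sigma<0)
$$
with $\beta'\geq0$. Differentiability at $0$ forces $\beta=\beta'=0$. By polarization $H_\sigma=H+\sigma P(f)$ on $\cD$. The right hand side is selfadjoint on each $\Hi_R$ and bounded relative to $H+N$, so it is essentially selfadjoint on $\cD$.
\end{proof}
Linearity in the profile is a conclusion of the theorem, not an assumption. Differentiability cannot be dropped, as the family $H_\sigma=H+\min_y(\sigma f(y))\,N$ shows.

Every profile is a limit of narrow profiles that are piecewise constant in $u$. Hence $V\mapsto T_V$ is the only coupling which is as in Theorem \ref{uniq} on intervals where a narrow profile is constant in $u$, obeys the composition law, and has the continuity property of Theorem \ref{dyn}(a).

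\subsection{Observables inside the wave}
Let $\varphi$ be a hermitian component of a Wightman field, on which the boosts $\Lambda_\lambda$ act by a power of $\lambda$. Suppose that $\varphi(h)\Omega$ is orthogonal to $\Omega$ and belongs to $\A(\lO)$ for all real test functions $h$ supported in $\lO$. Write $\|\varphi(h)\Omega\|^2=\int|\hat h|^2d\nu$ and assume $\nu\neq0$. We say that $\varphi$ has \emph{order $j$} if
$$
\int\frac{|\hat k(p_v,p_y)|^2}{(1+p_u)^{2j}}\,d\nu(p)<\infty
$$
for all test functions $k(v,y)$. Here $p_u,p_v\geq0$ are the spectral values of $H$ and $N$.

\begin{thm}\label{inside}
Let $V$ be a profile, $\lO$ an open set and $u=s$ a front that meets $\lO$.
\abc
\begin{enumerate}
\item If there is a field of order $0$, then $\A_V(\lO)\neq\C1$.
\item If there is a field of order $1$, then for all small $\tau>0$ there are half-fronts $\Sigma^+_{s+\tau}(f)\subset I^+(\lO)$ and $\Sigma_s^-(g)\subset I^-(\lO)$ with $\M_{s+\tau}(f)\cap\M_s(g)'\neq\C1$.
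\end{enumerate}
\end{thm}
By Lemma \ref{sep}, the operators in (b) commute with $\A_V(\lO_1)$ whenever $\lO_1$ is causally disjoint from $\lO$ and lies on one side of the thin slab $s\leq u\leq s+\tau$.

\begin{proof}
By covariance we may assume $s=0$ and $0\in\lO$. There are real test functions $k$ with arbitrarily small support around $0$ and $\int|\hat k|^2d\nu>0$. We note that a vector which belongs to the algebra of every neighborhood of a compact set $Z$ belongs to $\A[Z]$, because the union of their commutants is weakly dense in $\A[Z]'$.

(a) Let $h$ tend to $\delta(u)k(v,y)$. The vectors $\varphi(h)\Omega$ converge to a nonzero vector orthogonal to $\Omega$, which belongs to $\A[Z]$ for $Z=\{0\}\times\supp k$. So $\A[Z]\neq\C1$, and $Z\subset\lO$ is a carrier.

(b) Straight paths from a point of $\lO$ in the past of $0$, and to one in its future, give $\alpha\geq1$ and $0<\beta\leq1$ such that $q=\alpha|y|^2-\beta$ satisfies $\Sigma_\tau^+(q)\subset I^+(\lO)$ and $\Sigma_0^-(-q)\subset I^-(\lO)$ for small $\tau$. Put $q_1=2\alpha|y|^2-\beta/2$. Take $\supp k$ and $\tau$ so small that $[-\tau,\tau]\times\supp k$ lies in the Minkowski double cone with tips $\pm(\frac1{4\alpha},\frac\beta2,0)$. By Lemma \ref{loc}(b),
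\begin{equation}\label{two}
\A\big[[-\tau,0]\times\supp k\big]\subset\M(q_1),\qquad\A\big[[0,\tau]\times\supp k\big]\subset\M(-q_1)'.
\end{equation}

Let $h=\chi(u/\tau)k(v,y)$ with a real $\chi\in C_c^\infty(0,1)$ of integral $1$, and put
$$
\zeta(t)=e^{-itH}\varphi(1_{u<t}\,h)\Omega,\qquad0\leq t\leq\tau.
$$
Here the field is smeared in $u$ with $1_{u<0}\,\chi((u+t)/\tau)$. This function, and its image under any fixed power of $u\partial_u$, has support in $[-\tau,0]$ and total variation bounded independently of $t$ and $\tau$. So their Fourier transforms are $O(\min(\tau,1/p_u))$. As $\varphi$ has order $1$, $\zeta(t)$ exists and is smooth for $K$ and $N$. By dominated convergence, $\zeta(t)$ and each of its derivatives tend to zero as $\tau\to0$, uniformly in $t$. Since $q_1\geq w-2$, the vector $e^{2iN}\zeta(t)$ belongs to $\M(w)$. Lemma \ref{est}(b) gives $\sup_t\|P(w)\zeta(t)\|\to0$. On the other hand $\liminf_{\tau\to0}\|\zeta(\tau)\|/\tau>0$ by Fatou's lemma. Hence for small $\tau$
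\begin{equation}\label{small}
c\,\tau\sup_t\|P(w)\zeta(t)\|<\|\zeta(\tau)\|,
\end{equation}
where $c$ is a common constant in (\ref{growth}) on $[0,1]$ for the narrow cutoffs of $V$.

By Theorem \ref{dyn}(a),(b), $T_V(0,\tau)$ is the strong limit of a sequence of products (\ref{trotter}) with $|\phi_j|\leq\epsilon cw$. For one such product let $T_j$ consist of its first $2j$ factors, and put
$$
\xi=\sum_{j=1}^mT_{j-1}\big(e^{i\epsilon H}\zeta(u_j)-\zeta(u_{j-1})\big)=T_m\zeta(\tau)+\sum_{j=1}^mT_j\big(e^{-iP(\phi_j)}-1\big)\zeta(u_j).
$$
The norm of the last sum is at most the left hand side of (\ref{small}). The bracket in the first sum belongs to $\A[[0,\epsilon]\times\supp k]$. So by (\ref{two}) the $j$-th term of that sum belongs to
$$
\ad(T_{j-1}e^{i\epsilon H})\M(q_1)\ \cap\ \ad T_{j-1}\,\M(-q_1)'.
$$
For small $\tau$, one step (\ref{step}) lowers a function $\alpha'|y|^2+\beta'$ with $|\alpha'|\leq2\alpha$ by at most $\epsilon(c+16\alpha^2)w$. If $\tau(c+16\alpha^2)\leq\beta/2$, then during at most $m$ steps $q_1$ stays above $q$, and $-q$ stays above $-q_1$. Therefore $\xi$ belongs to $\ad T_m\,\M(q)\cap\M(-q)'$.

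Take a weak limit point $\xi_\infty$ of the vectors $\xi$ along the sequence of products. It is orthogonal to $\Omega$, and it is nonzero by (\ref{small}). A word in fixed elements of $\M(-q)$ and $\M(q)'$, the latter conjugated by $T_m$, converges strongly together with its adjoint. So the relation $(\xi,B\Omega)=(\Omega,B\xi)$ passes to the limit, and $\xi_\infty$ belongs to $\M_\tau(q)\cap\M_0(-q)'$. This algebra is therefore not trivial.
\end{proof}
Suppose $d\nu=p_v^{2l}\int d\rho(m^2)\,\delta(p^2-m^2)\,dp$ on the forward cone, with $l\geq1$. Then $\varphi$ has order $0$ if $\rho$ is finite, and order $1$ if $\int(1+m^2)^{-2}d\rho<\infty$. The component $T_{vv}$ of a stress tensor of canonical dimension $d=n+2$ has $d\rho\sim m^{d-4}dm^2$ for large $m$. So part (b) applies to every theory with such a stress tensor in three, four or five dimensions.

\subsection{Concrete examples}
\begin{description}
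\item[Plane waves.] For $V=\sum A_{ij}(u)y_iy_j$ with $A$ symmetric and traceless, $g_V$ solves the vacuum Einstein equations. The maps (\ref{milne}) with $\ddot b=-2Ab$ and $\chi=\frac12b\cdot\dot b+\text{const}$ form a Heisenberg group of isometries. Theorem \ref{net} provides a covariant net with an invariant vacuum on these space-times, for every Minkowski theory as in section 3.1.

\item[Shock waves.] The impulsive wave $V=\delta(u)\phi(y)$, with $\phi\in\F$ continuous, consists of two flat halves glued by the shift $v\mapsto v-\phi(y)$. Assign $\A(\lO)$ to regions in $u<0$ and $\ad e^{iP(\phi)}\A(\lO)$ to regions in $u>0$. This net is local by Lemma \ref{loc}(a) and Theorem \ref{cuts}(c), and $\Omega$ is cyclic for all its local algebras.

\item[The free scalar field.] The one-particle space is $L^2(dp_v\,dy/p_v)$, and $\gamma_a$ acts by $e^{ip_va(y)}$. The real subspace of $W$ is a constant direct integral over $y$ (\cite{mtw22}). Second quantization preserves intersections (\cite{ar63}), so Theorem \ref{cuts}(d) shows that $P(f)$ is the second quantization of $p_vf(y)$. On one-particle states (\ref{schr}) becomes
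$$
i\partial_u\psi=\frac{m^2-\nabla_y^2}{2p_v}\,\psi+p_vV\psi,
$$
which is the Klein--Gordon equation of $g_V$.

\item[The weakly coupled $\varphi^4_3$ model.] It fulfills the Wightman axioms (\cite{fo76}) and generates a local net (\cite{ss76}, \cite{df77}). Its K\"all\'en--Lehmann measure is finite (\cite{fss76}), so $\partial_v\varphi$ has order $0$. This interacting model therefore extends to all three-dimensional space-times (\ref{metric}) with (\ref{growth}), with nontrivial observables in every open set.
\end{description}

\section{Conclusion}
In \cite{bb99}, \cite{bs04} and \cite{st08}, equilibrium for accelerated observers selects a vacuum for a given net on a highly symmetric space-time. We have seen that the same condition on Minkowski space-time also fixes the dynamics and the vacuum of the theory in gravitational waves with almost no symmetry.

Two points remain open. We have not proved the Reeh-Schlieder property for bounded regions lying entirely in the curved part of the space-time. Also, for theories without a field of order $0$, which is the expected situation for interacting theories in four dimensions, we do not know whether the observables of Theorem \ref{inside}(b) can be chosen to commute when they lie side by side in the same slab. For this reason they were not included in $\A_V$. It would also be interesting to carry out the construction for waves on de-Sitter and Anti-de-Sitter backgrounds, where section 2 applies unchanged.

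\end{document}
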